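# Nonuniqueness of weak solutions to the Benjamin–Ono and Korteweg–de Vries equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a convex integration scheme for one-dimensional dispersive equations with a quadratic derivative nonlinearity, on the line and on the torus. For the Benjamin–Ono equation we find $s>0$ such that every smooth initial datum, including zero, has infinitely many distributional solutions in $C([0,T];H^s)$. Hence the equation is not unconditionally well-posed in $L^2$. On the torus, uniqueness in $C([0,T];L^2)$ fails for every $L^2$ datum. For the Korteweg–de Vries equation we obtain nonuniqueness in $C([0,T];H^{-1})\cap L^q(0,T;H^s)$ for some $q>2$ and $s>0$. In all cases the nonlinearity is an integrable function. One step of the scheme resembles the splitting of the stress into an average and a fluctuation which Boutros, Markfelder and Titi introduced for the primitive equations.

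**Mathematics Subject Classification:** 35Q53 (primary), 35A02, 35D30 (secondary)

## 1 Introduction

### 1.1 The equations and the uniqueness problem

We study real-valued solutions of
$$\partial_tu+\mathcal Lu+\partial_x(u^2)=0,\qquad \mathcal L=\partial_x|D|^\alpha,\qquad 1\le\alpha\le2, \tag{1.1}$$
where $x\in\Omega$, and $\Omega$ is either $\mathbb R$ or $\mathbb T=\mathbb R/2\pi\mathbb Z$. The family contains the following equations.

- For $\alpha=1$ it is the Benjamin–Ono equation, with $\mathcal L=\mathcal H\partial_x^2$ and $\mathcal H$ the Hilbert transform.
- For $\alpha=2$ it is the Korteweg–de Vries (KdV) equation, up to the reflection $u(x)\mapsto-u(-x)$.
- For $1<\alpha<2$ it is the dispersion-generalised Benjamin–Ono equation.

Following Kato [15], uniqueness in $H^s$ is called *unconditional* if it holds among all distributional solutions in $C([0,T];H^s)$. For (1.1) the question makes sense exactly when $s\ge0$. For KdV it has a positive answer in this whole range. For the Benjamin–Ono equation the answer near $L^2$ has remained open, as far as we know. We show that it is negative.

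### 1.2 Overview of earlier work

The Benjamin–Ono and KdV equations have global smooth solutions for data in $H^\infty=\bigcap_kH^k$; see [1, 3]. After Tao [25] introduced his gauge transform, well-posedness of the Benjamin–Ono equation in $L^2$ was proved in [13] on the line and in [21] on the torus. The sharp range $s>-1/2$ was reached in [11, 16]. These theorems give uniqueness in an auxiliary space or among limits of smooth solutions.

Unconditional uniqueness was studied in [7, 22]. Kishimoto [18] proved it on the torus for $s>1/6$. The best result known to us is that of Mosincat and Pilod [23], who proved it on both domains for $s>3-\sqrt{33}/2\approx0.128$.

The KdV equation is well-posed in $H^{-1}$ [14, 17]. Its unconditional uniqueness in $L^2$ is due to Zhou [26] on the line and to Babin, Ilyin and Titi [2] on the torus.

The earlier nonuniqueness results closest to ours concern solutions whose nonlinearity is not an integrable function. Christ [9] constructed such generalised solutions in negative Sobolev spaces, using high frequencies to force low ones. Gismondi, Ma, Pathak and Radu [12] used convex integration for the periodic generalised KdV equations, just below the integrability that the nonlinearity requires.

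Convex integration entered fluid dynamics in [10]. Spatial intermittency and temporal correctors were used in [6], travelling concentrated profiles in [5, 20], and temporal intermittency in [8]. Boutros, Markfelder and Titi [4] treated the primitive and Prandtl equations. Their scheme is compared with ours in section 1.4.

### 1.3 Definitions and main results

#### 1.3.1 Notation

- We write $\omega(\xi)=\xi|\xi|^\alpha$, so that $\mathcal L$ has symbol $i\omega$.
- The weight $\rho$ equals $1$ on $\mathbb T$ and $(1+x^2)^{-1}$ on $\mathbb R$.
- The symbol $\partial^j$ denotes any space-time derivative of order $j$.
- Time intervals are omitted from norms, as in $\|\cdot\|_{L^p(L^2)}$.
- Constants in $\lesssim$ depend only on $\alpha$ and on the order of differentiation.

We distinguish two cases, each with an exponent $p$ and a solution space $X_s(I)$.

| Case | Range | $p$ | $X_s(I)$ |
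|---|---|---|---|
| (A) | $1\le\alpha<7/6$ | $\infty$ | $C(I;H^s)$ |
| (B) | $7/6\le\alpha\le2$ | $2$ | $C(I;H^{-1})\cap L^{2/(1-s)}(I;H^s)$ |

#### 1.3.2 Weak solutions

**Definition 1.1.** Let $I$ be a compact interval. A function $u\in L^2(I\times\Omega)\cap C(I;H^{-1})$ is a *weak solution* of (1.1) if
$$\int_I\int_\Omega\big(u\,\partial_t\varphi+u\,\mathcal L\varphi+u^2\partial_x\varphi\big)\,dx\,dt=0$$
for every smooth $\varphi$ compactly supported in the interior of $I\times\Omega$.

Two weak solutions on adjacent intervals which agree at the common endpoint form a weak solution on the union.

#### 1.3.3 Results on the line and on the torus

**Theorem 1.2.** *For each $\alpha\in[1,2]$ there is $s>0$ with the following property. Let $\Omega=\mathbb R$ or $\mathbb T$, and let $u_0\in H^\infty(\Omega)$. For every sufficiently small $T>0$ there are infinitely many weak solutions $u\in X_s([0,T])$ of (1.1) with $u(0)=u_0$ and $u(T)\in H^\infty$.*

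For $\alpha=1$ and $\alpha=2$ these solutions continue as smooth solutions for all $t\ge T$. The case $\alpha=1$ answers the question of section 1.1.

**Corollary 1.3.** *There is $s>0$ such that unconditional uniqueness for the Benjamin–Ono equation fails in $H^{s'}(\mathbb R)$ and in $H^{s'}(\mathbb T)$ for every $s'\in[0,s]$.*

For KdV, Theorem 1.2 shows that the bound $u\in L^\infty(L^2)$ in the uniqueness theorems of [2, 26] cannot be replaced by $u\in L^2(L^2)$.

#### 1.3.4 Gluing and rough data on the torus

**Theorem 1.4.** *Let $I=[t_0,t_1]$ with $0<|I|\le1$. Let $u_1,u_2$ be smooth solutions of (1.1) on $I\times\mathbb T$ with the same mean, and put $D_0=\|u_1-u_2\|_{C(L^2)}$. With $s$ as in Theorem 1.2, for every $\varepsilon>0$ there is a weak solution $u\in X_s(I)$ such that $u(t_0)=u_1(t_0)$, $u(t_1)=u_2(t_1)$ and*
$$\|u-u_2\|_{L^p(L^2)}\lesssim D_0+(D_0/|I|)^{1/2}+\varepsilon .$$

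**Corollary 1.5.** *Let $\alpha=1$. Suppose that $u_0\in L^2(\mathbb T)$ and $u_*\in C^\infty(\mathbb T)$ have the same mean. Then there is a weak solution $u\in C([0,2];L^2)$ with $u(0)=u_0$ and $u(2)=u_*$. In particular, every $L^2$ datum has infinitely many weak solutions in this class.*

*Proof.* We use Molinet's theorem [21]: if smooth data converge in $L^2(\mathbb T)$, then the corresponding smooth solutions converge in $C([0,1];L^2)$. Hence there are global smooth solutions $v_j$, $j\ge0$, with the mean of $u_0$, such that $v_j(0)\to u_0$ in $L^2$ and $\|v_{j+1}-v_j\|_{C([0,1];L^2)}\le4^{-j}$.

On $[2^{-j-1},2^{-j}]$ we apply Theorem 1.4 with $u_1=v_{j+1}$, $u_2=v_j$ and $\varepsilon=2^{-j}$. The resulting solution is within $C2^{-j/2}$ of $v_j$ in $C(L^2)$. These pieces form a weak solution in $C([0,1];L^2)$ with datum $u_0$. On $[1,2]$ we glue $v_0$ to the smooth solution which equals $u_*$ at $t=2$. ∎

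**Remark 1.6.** The exponent $s$ produced by the proof is very small. The range between $s$ and the threshold of [23] remains open for the Benjamin–Ono equation. We do not claim that the value $7/6$ is sharp.

### 1.4 Remarks on the method and outline

Two obstacles stand in the way of convex integration for (1.1). In one dimension there is no nonconstant profile whose square has zero derivative, so the oscillating part of the quadratic term is as large in $L^1$ as the stress it should cancel. Moreover there is no pressure, so a square can only cancel a stress of one sign.

Both obstacles occur in the vertical direction of the primitive equations. The idea of [4] is to split the stress into its vertical average and its fluctuation. Each part receives its own perturbation, its own inverse operator and its own scaling of the intermittency functions. A similar splitting appears here in the variable $y=\sigma(x-ct)$, which moves with a wave packet.

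- The average cancels the old stress. For KdV it does so only after a further average in time, as in [4, 8].
- The fluctuation is removed by a second perturbation. It is built from the periodic primitive in $y$, which plays the role of the vertical inverse divergence of [4], and is scaled with the squares of the intermittency functions.

In [4] a fluctuating error stays in the stress and is small only in a negative Besov norm, which leads to generalised solutions. Here the large group velocity $c$ lets us remove it, so the stress is small in $L^1$. The second harmonic of the packet is removed by a normal form correction, as in [24, 2].

The sign problem also arises for compressible fluids. In [19] it is solved by adding the supremum of the stress, which is too expensive for a concentrated error. We add instead a nonnegative majorant which travels with the error. Its average is small, and its fluctuation is removed by the same second perturbation.

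Section 2 states the inductive proposition and deduces the theorems. Section 3 contains preliminaries, and section 4 defines the perturbation and the new stress. These are estimated in sections 5 and 6.

## 2 The inductive proposition

Fix $I=[t_0,t_1]$ with $0<|I|\le1$, and let $d(t)=\operatorname{dist}(t,\{t_0,t_1\})$. The relaxed equation is
$$\partial_tu+\mathcal Lu+\partial_x(u^2+R)=0. \tag{2.1}$$

**Definition 2.1.** A *subsolution of size $M$* is a distributional solution $(u,R)$ of (2.1) with $u,R\in C^1(I\times\Omega)$ and $u\in C(I;H^1)$, such that $R=0$ at $t_0$ and $t_1$, and
$$|u|+|\partial u|\le M,\qquad \|u\|_{C(H^1)}\le M,\qquad R+|\partial R|\le M\rho,\qquad R\ge M^{-1}d^2\rho .$$

A subsolution of size $M$ also has every larger size.

**Proposition 2.2.** *There are integers $b,M_0\ge2$, depending only on $\alpha$, with the following property. Let $(u,R)$ be a subsolution of size $M$, where $M\ge M_0$ is an integer. Then there is a subsolution $(u',R')$ of size $M^b$ such that $u'=u$ at $t_0$ and $t_1$, and*
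$$\|R'\|_{L^{p/2}(L^1)}\le M^{-1}, \tag{2.2}$$
$$\|u'-u\|_{L^p(L^2)}\le2\|R\|_{L^{p/2}(L^1)}^{1/2}+M^{-1}, \tag{2.3}$$
$$\|u'-u\|_{C(H^{-1})}\le M^{-1}. \tag{2.4}$$

We first draw the consequences. Set $s=1/(4b^2)$.

**Proposition 2.3.** *Let $(v,R)$ be a subsolution and let $\varepsilon>0$. There is a weak solution $u\in X_s(I)$ which agrees with $v$ at $t_0$ and $t_1$ and satisfies*
$$\|u-v\|_{C(H^{-1})}\le\varepsilon,\qquad \|u-v\|_{L^p(L^2)}\le2\|R\|_{L^{p/2}(L^1)}^{1/2}+\varepsilon .$$

*Proof.* Let $m$ be a large integer and put $m_q=m^{b^q}$. Starting from $(v_0,R_0)=(v,R)$, Proposition 2.2 gives subsolutions $(v_q,R_q)$ of size $m_q$. For $q\ge1$,
$$\|v_{q+1}-v_q\|_{L^p(L^2)}\le3m_{q-1}^{-1/2},\qquad \|v_{q+1}-v_q\|_{C(H^1)}\le2m_{q-1}^{b^2}.$$
Since $sb^2-(1-s)/2<-1/5$, interpolation gives
$$\|v_{q+1}-v_q\|_{L^{p/(1-s)}(H^s)}\lesssim m_{q-1}^{-1/5}.$$
Together with (2.4), this shows that $v_q$ converges in $X_s(I)$ to a limit $u$. Then $v_q^2\to u^2$ and $R_q\to0$ in $L^1(I\times\Omega)$, so $u$ is a weak solution. The endpoint values are preserved at every step. The two estimates follow by summing (2.3) and (2.4) and taking $m$ large. ∎

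*Proof of Theorem 1.2.* Let $\rho_1=\rho$ on $\mathbb R$ and $\rho_1=2+\cos x$ on $\mathbb T$. For $T\le1$ and $\beta\in(0,1]$ put
$$R^\beta=\beta\,t^2(T-t)^2\rho_1(x).$$
The operator $\mathcal L$ is skew-adjoint and commutes with derivatives. The classical energy method [1, 3] therefore solves (2.1), with $R=R^\beta$ regarded as a given force and with datum $u_0$. The solution $v^\beta$ belongs to $C^\infty([0,T];H^\infty)$, provided $T$ is small in terms of $\|u_0\|_{H^2}$.

Each $(v^\beta,R^\beta)$ is a subsolution on $[0,T]$. The functions $v^\beta$ are pairwise distinct, because the forces $\partial_xR^\beta$ are. Take any finite number of them, and apply Proposition 2.3 with $\varepsilon$ less than half their least distance in $C(H^{-1})$. This gives the same number of distinct weak solutions with the required properties. ∎

*Proof of Theorem 1.4.* Let $\chi(t)\in[0,1]$ be smooth, equal to $1$ on the first third of $I$ and to $0$ on the last third, with $|\chi'|\lesssim|I|^{-1}$. The difference $z=u_1-u_2$ has mean zero, and its mean-free primitive satisfies $|\partial_x^{-1}z|\lesssim D_0$. Put $v=u_2+\chi z$ and
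$$R=\chi(1-\chi)z^2-\chi'\partial_x^{-1}z+\Big(\frac{C_0D_0}{|I|}+\varepsilon^2\Big)\frac{(t-t_0)^2(t_1-t)^2}{|I|^4}.$$
Since $\chi u_1^2+(1-\chi)u_2^2=v^2+\chi(1-\chi)z^2$, the pair $(v,R)$ solves (2.1). If $C_0$ is a large absolute constant, the term containing it dominates $|\chi'\partial_x^{-1}z|$. Thus $(v,R)$ is a subsolution, and $\|R\|_{C(L^1)}\lesssim D_0^2+D_0/|I|+\varepsilon^2$. Proposition 2.3 completes the proof. ∎

The rest of the paper proves Proposition 2.2. From now on $(u,R)$ is a subsolution of size $M\ge M_0$, and $M_0$ is increased whenever necessary.

## 3 Preliminaries

### 3.1 The parameters

Let $n$ be an integer, to be fixed in terms of $\alpha$. Set
$$\Lambda=M^{17},\qquad \sigma=\Lambda^7,\qquad \lambda=\Lambda^{3n},\qquad r=\lambda^{-1/3},\qquad \kappa=\begin{cases}1&\text{in case (A)},\\ \lambda^{2\alpha-13/6}&\text{in case (B)}.\end{cases}$$
Here $\lambda$ is the carrier frequency and $\sigma$ is the frequency of the envelopes. The parameters $r$ and $\kappa\ge1$ measure concentration in space and in time.

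**Lemma 3.1.** *Let $\gamma=7/6-\alpha$ in case (A) and $\gamma=1/12$ in case (B). Each of the numbers*
$$\lambda^{\alpha-7/6}\kappa^{-1/2},\qquad \lambda^{-\alpha}\kappa,\qquad \lambda^{1/2-\alpha}\kappa^{1/2},\qquad \lambda^{-1}\kappa^{1/2},\qquad \lambda^{-1/3}$$
*is at most $\lambda^{-\gamma}$.*

*Proof.* In case (A) this is immediate, since $\gamma\le1/6$. In case (B) the first four exponents are $-1/12$, $\alpha-13/6$, $-7/12$ and $\alpha-25/12$, and $\alpha\le2$. ∎

We write $F=O(Y)$ if
$$|F|\le\Lambda^C\,Y\rho,$$
where $C$ depends on $\alpha$ but not on $n$ or $M$. Note that this notation includes the weight and absorbs powers of $\sigma$. Only finitely many such constants $C$ occur below. We fix $n$ so large that
$$\Lambda^C\lambda^{-\gamma}\le\Lambda^{-3}\quad\text{for all of them.} \tag{3.1}$$

### 3.2 The dispersion operator

**Lemma 3.2.** *Let $\mu\ge1$, and let $f$ be a smooth function on $\Omega$ with $|\partial_x^jf|\le\mu^j\rho$ for $0\le j\le4$. Then*
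$$|\mathcal Lf|\lesssim\mu^{1+\alpha}\rho, \tag{3.2}$$
*and for every integer $k\ge\mu$,*
$$\big|\mathcal L(fe^{ikx})-\big(i\omega(k)f+\omega'(k)\partial_xf\big)e^{ikx}\big|\lesssim k^{\alpha-1}\mu^2\rho. \tag{3.3}$$

*Proof.* We regard periodic functions as functions on $\mathbb R$. Convolution preserves a bound by a multiple of $\rho$ in two situations:

- the kernel is bounded by $(1+x^2)^{-1}$;
- the kernel is bounded by $\nu(1+\nu|x|)^{-4}$ with $\nu\ge1$. The constant is then independent of $\nu$, because $\rho(x-x')\lesssim(1+x'^2)\rho(x)$.

Let $\eta$ be a smooth cutoff, equal to $1$ for $|\xi|\le1/4$ and supported in $|\xi|\le1/2$. By homogeneity,
$$\mathcal L=(i\omega\eta)(D)+\sum_{l\ge0}2^{l(1+\alpha)}\psi(D/2^l),\qquad \psi\in C_c^\infty(\mathbb R\setminus\{0\}).$$
The symbol $\omega\eta$ has compact support and a bounded second derivative, so its kernel is of the first type. The $l$-th term, applied to $f$, is bounded by a constant times $2^{l(1+\alpha)}\min\{1,(\mu2^{-l})^4\}\rho$. Summing, and using $1+\alpha<4$, gives (3.2).

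For (3.3), write $f=f_1+f_2$ with $f_1=\eta(D/k)f$. Taylor's formula gives
$$\big(\omega(k+\xi)-\omega(k)-\omega'(k)\xi\big)\eta(\xi/k)=k^{\alpha-1}\xi^2\psi_1(\xi/k)$$
with a fixed $\psi_1\in C_c^\infty$. Hence $f_1$ contributes at most a constant times $k^{\alpha-1}\mu^2\rho$.

Next, $1-\eta(\xi)=\xi^2\psi_2(\xi)$, where $\psi_2$ and all its derivatives are integrable. We use this identity for $j\le2$, and the bound $|\partial_x^jf_2|\lesssim\mu^j\rho$ for $j=3,4$. This gives
$$|\partial_x^jf_2|\lesssim(\mu/k)^2k^j\rho,\qquad 0\le j\le4.$$
By (3.2) with $k$ in place of $\mu$, we get $|\mathcal L(f_2e^{ikx})|\lesssim k^{\alpha-1}\mu^2\rho$. The terms $\omega(k)f_2$ and $\omega'(k)\partial_xf_2$ obey the same bound. ∎

### 3.3 Building blocks and intermittency

Fix nonnegative functions $\Theta_1,\Theta_2,\Theta_3\in C_c^\infty((-\pi,\pi))$ with $\int\Theta_i^2=2\pi$, such that $\Theta_{i+1}>0$ on $\operatorname{supp}\Theta_i$. For $0<\epsilon\le1$ let $\Theta_{i,\epsilon}$ be the $2\pi$-periodic extension of $\epsilon^{-1/2}\Theta_i(\cdot/\epsilon)$. Its square has mean one. Therefore
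$$h_{i,\epsilon}(z)=\int_0^z(\Theta_{i,\epsilon}^2-1)$$
is periodic. For $j\ge0$ we have
$$|\Theta_{i,\epsilon}^{(j)}|\lesssim\epsilon^{-1/2-j},\qquad |h_{i,\epsilon}^{(j)}|\lesssim\epsilon^{-j}. \tag{3.4}$$

The group velocity, the phase and the moving variable are
$$c=\omega'(\lambda)=(1+\alpha)\lambda^\alpha,\qquad \theta=\lambda x-\omega(\lambda)t,\qquad y=\sigma(x-ct).$$
The envelopes and the temporal intermittency functions are
$$\varphi_i=\Theta_{i,r}(y),\qquad g_i=\begin{cases}1&\text{in case (A)},\\ \Theta_{i,1/\kappa}(\sigma t)&\text{in case (B)}.\end{cases}$$
Since $\lambda$ and $\sigma$ are integers, $e^{i\theta}$ and $\varphi_i$ are well defined on $\mathbb T$. Integration by parts gives, for $A\in W^{1,1}(\Omega)$,
$$\Big|\int_\Omega A(\varphi_i^2-1)\,dx\Big|\lesssim\sigma^{-1}\|\partial_xA\|_{L^1}. \tag{3.5}$$
In the same way, for $e\in C^1(I)$ vanishing at the endpoints,
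$$\Big|\int_Ie\,(g_i^2-1)\,dt\Big|\lesssim\sigma^{-1}\|e'\|_{L^1}. \tag{3.6}$$
We also note that $\|g_i\|_{L^p(I)}\lesssim1$.

### 3.4 The amplitude

Put $\tau=M^{-3}$ and $\delta=M^{-7}/4$. Then $R\ge\delta\rho$ on $\{d\ge\tau/2\}$.

**Lemma 3.3.** *There is a smooth real function $a$, supported in $\{d\ge\tau\}$, such that*
$$|\partial^ja|\lesssim\Lambda^{j+1}\rho,\qquad a^2\le R,\qquad \|R-a^2\|_{L^\infty(L^1)}\lesssim M^{-2}, \tag{3.7}$$
$$R-a^2\ge\delta\rho/4\quad\text{on }\{d\ge\tau/2\}. \tag{3.8}$$

*Proof.* Let $R_*$ be the space-time mollification of $R$ at scale $M^{-9}$. On $\{d\ge\tau\}$ we have
$$|R-R_*|\le CM^{-8}\rho\le\delta\rho/4,\qquad |\partial^jR_*|\lesssim M^{1+9j}\rho.$$
On this set $S=R_*-\delta\rho/2$ therefore satisfies $\delta\rho/4\le S\lesssim M\rho$, and $|\partial^jS|\lesssim M^{17j}S$ for $j\ge1$.

Choose a cutoff $\chi\in[0,1]$ with $|\partial^j\chi|\lesssim M^{3j}$, equal to $1$ on $\{d\ge2\tau,\ |x|\le M^3\}$ and supported in $\{d\ge\tau,\ |x|\le2M^3\}$. On $\mathbb T$ the conditions on $x$ are omitted. Put $a=\chi\sqrt S$. Since $\rho^{1/2}\lesssim M^3\rho$ on $\operatorname{supp}\chi$, the chain rule gives $|\partial^ja|\lesssim M^{4+17j}\rho$.

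Moreover,
$$R-a^2=(1-\chi^2)R+\chi^2(R-R_*+\delta\rho/2).$$
The last bracket lies between $\delta\rho/4$ and $\delta\rho$, which gives $a^2\le R$ and (3.8). Since $R$ vanishes at the endpoints, $R\le2M\tau\rho$ on $\{d\le2\tau\}$. On the line we also have $\int_{|x|\ge M^3}R\,dx\le2M^{-2}$. This proves the last bound in (3.7). ∎

## 4 The perturbation and the new stress

### 4.1 The majorant and the splitting

Choose time cutoffs $\zeta_2,\zeta_3\in[0,1]$ with $|\partial^j\zeta_i|\lesssim M^{3j}$ such that

- $\zeta_2=1$ for $d\ge\tau$, and $\zeta_2=0$ for $d\le3\tau/4$;
- $\zeta_3=1$ for $d\ge3\tau/4$, and $\zeta_3=0$ for $d\le\tau/2$.

Put
$$A_1=a^2,\qquad A_2=\Lambda^{-2}\zeta_2\rho,\qquad A_3=\Lambda^{-2}\zeta_3\rho.$$
These functions satisfy
$$|\partial^jA_i|\lesssim\Lambda^{j+2}\rho. \tag{4.1}$$

The amplitude of the wave packet and the majorant are
$$f=a\,g_1\varphi_1,\qquad P=A_2g_2^2\varphi_2^2+A_3g_3^2 .$$
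We split $f^2+P=\overline F+\widetilde F$ into its average and its fluctuation with respect to $y$:
$$\overline F=\sum_{i=1}^3A_ig_i^2,\qquad \widetilde F=\sum_{i=1}^2A_ig_i^2(\varphi_i^2-1).$$

### 4.2 The perturbation

We set $u'=u+\partial_xW$, where $W=W_p+W_s+W_f+W_t$ is defined as follows. The principal part is
$$W_p=\sqrt2\,\lambda^{-1}f\sin\theta .$$
The corrector for the second harmonic is
$$W_s=-\Delta^{-1}f^2\sin2\theta,\qquad \Delta=\omega(2\lambda)-2\omega(\lambda)=(2^{1+\alpha}-2)\lambda^{1+\alpha},$$
where $\Delta$ is a number. The perturbation which removes the fluctuation is
$$W_f=(c\sigma)^{-1}\sum_{i=1}^2A_ig_i^2\,h_{i,r}(y).$$
The temporal corrector is $W_t=0$ in case (A), and
$$W_t=-\sigma^{-1}\sum_{i=1}^3A_i\,h_{i,1/\kappa}(\sigma t)$$
in case (B). We abbreviate
$$w_p=\partial_xW_p,\qquad w_c=\partial_x(W_s+W_f),\qquad w_t=\partial_xW_t.$$

### 4.3 The new stress

Define
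$$R'=R-\big(\partial_tW+\mathcal LW+2u\,\partial_xW+(\partial_xW)^2\big). \tag{4.2}$$
Differentiating in $x$ shows that $(u',R')$ solves (2.1). On $\{d\le\tau/2\}$ we have $W=0$, and hence $(u',R')=(u,R)$.

The resonant error and the temporal error are
$$E_{\rm res}=\sqrt2\,\lambda^{-1}(\partial_tf+c\,\partial_xf)\sin\theta+2(u+w_t)w_p,$$
$$E_{\rm tem}=(\partial_t+\mathcal L)W_t+\sum_{i=1}^3A_i(g_i^2-1)+2uw_t+w_t^2.$$
The oscillation error is $E_{\rm osc}=E_1+\dots+E_5$, where
$$\begin{aligned}
E_1&=(\partial_t+\mathcal L)W_p-\sqrt2\,\lambda^{-1}(\partial_tf+c\,\partial_xf)\sin\theta,\\
E_2&=w_p^2-f^2(1+\cos2\theta),\\
E_3&=(\partial_t+\mathcal L)W_s+f^2\cos2\theta,\\
E_4&=(\partial_t+\mathcal L)W_f+\widetilde F,\\
E_5&=2(u+w_t+w_p)w_c+w_c^2 .
\end{aligned}$$

**Lemma 4.1.** *We have*
$$R'=\big(R-a^2-A_2-A_3-E_{\rm tem}\big)+\big(P-E_{\rm res}-E_{\rm osc}\big). \tag{4.3}$$

*Proof.* Adding the definitions and using (4.2), we find
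$$E_{\rm res}+E_{\rm osc}+E_{\rm tem}=(R-R')-f^2+\widetilde F+\overline F-\sum_{i=1}^3A_i .$$
Since $\overline F+\widetilde F-f^2=P$ and $A_1=a^2$, this is (4.3). ∎

## 5 Estimates on the perturbation

### 5.1 Pointwise bounds

Let $K$ be the set of $(t,x)$ with $d(t)\ge\tau$, $t\in\operatorname{supp}g_1$ and $y\in\operatorname{supp}\Theta_{1,r}$. Define
$$G(t)=\begin{cases}\kappa&\text{if }d(t)\ge3\tau/4\text{ and }t\in\operatorname{supp}g_2,\\0&\text{otherwise.}\end{cases}$$
Because the supports of the $\Theta_i$ and of the cutoffs are nested,
$$\kappa\mathbf 1_K\le G,\qquad \kappa r^{-1}\mathbf 1_K\lesssim\zeta_2g_2^2\varphi_2^2,\qquad G\lesssim\zeta_3g_3^2. \tag{5.1}$$
In particular $\|G^{1/2}\|_{L^p(I)}\lesssim1$.

**Lemma 5.1.** *For $0\le j\le4$,*
$$\partial_x^jf=O(\kappa^{1/2}r^{-1/2-j}\mathbf 1_K),\qquad \partial_tf+c\,\partial_xf=O(\lambda^\alpha\kappa^{1/2}r^{-1/2}\mathbf 1_K), \tag{5.2}$$
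$$\partial_x^jW_f=O(\lambda^{-\alpha}r^{-j}G),\qquad W_s=O(\lambda^{-1-\alpha}r^{-1}G), \tag{5.3}$$
$$w_p=O(\kappa^{1/2}r^{-1/2}\mathbf 1_K),\qquad w_c=O(\lambda^{-\alpha}r^{-1}G), \tag{5.4}$$
$$|\partial_x^jW_t|\lesssim\Lambda^{j-5}\rho. \tag{5.5}$$

*Proof.* The first bound in (5.2) follows from (3.4) and (3.7). Since $(\partial_t+c\,\partial_x)\varphi_1=0$,
$$\partial_tf+c\,\partial_xf=\varphi_1\big(\partial_t(ag_1)+c\,g_1\partial_xa\big).$$
The second bound follows from $|g_1'|\lesssim\sigma\kappa^{3/2}$ and $\kappa\le\lambda^\alpha$.

The bounds (5.3) and (5.5) follow from the definitions, (3.4) and (4.1). For (5.4) we use in addition that an $x$-derivative of $W_p$ or $W_s$ costs at most a factor $\lambda$, because $r^{-1}\le\lambda$. ∎

### 5.2 Norm bounds

**Lemma 5.2.** *The estimates (2.3) and (2.4) hold.*

*Proof.* By (3.5) and (4.1),
$$\int_\Omega f^2\,dx\le g_1^2\Big(\int_\Omega a^2\,dx+C\Lambda^{-4}\Big). \tag{5.6}$$
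In case (A) we take the supremum in time. In case (B) we integrate in time and use (3.6). Since $a^2\le R$, in both cases
$$\|f\|_{L^p(L^2)}^2\le\|R\|_{L^{p/2}(L^1)}+C\Lambda^{-4}.$$

Next, by Lemma 5.1 and the identity $G=\kappa^{1/2}G^{1/2}$,
$$\partial_xW-\sqrt2f\cos\theta=O\big((\lambda^{-1/2}+\lambda^{1/3-\alpha}\kappa^{1/2})G^{1/2}\big)+w_t .$$
By Lemma 3.1, (3.1) and (5.5), the right-hand side has $L^p(L^2)$ norm at most $C\Lambda^{-3}$. This proves (2.3).

For (2.4) it suffices to bound $\|W\|_{C(L^2)}$. From (5.6) we get $\|W_p\|_{C(L^2)}\lesssim\Lambda\lambda^{-1}\kappa^{1/2}$. From (5.3) we get $W_s+W_f=O(\lambda^{-\alpha}\kappa)$. Lemma 3.1, (3.1) and (5.5) now give $\|W\|_{C(L^2)}\lesssim\Lambda^{-3}$. ∎

## 6 Estimates on the stress

### 6.1 The resonant error

**Lemma 6.1.** $|E_{\rm res}|\le A_2g_2^2\varphi_2^2$.

*Proof.* We use (5.2), (5.4), the bound $|u+w_t|\le\Lambda$ and $\alpha\ge1$. They give
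$$E_{\rm res}=O(\lambda^{\alpha-1}\kappa^{1/2}r^{-1/2}\mathbf 1_K)=O\big(\lambda^{\alpha-7/6}\kappa^{-1/2}\cdot\kappa r^{-1}\mathbf 1_K\big).$$
By Lemma 3.1, (3.1) and (5.1), we obtain $|E_{\rm res}|\lesssim\Lambda^{-3}\zeta_2g_2^2\varphi_2^2\rho$. Since $A_2=\Lambda^{-2}\zeta_2\rho$, the claim follows for large $M_0$. ∎

### 6.2 The oscillation error

**Lemma 6.2.** $|E_{\rm osc}|\le A_3g_3^2$.

*Proof.* By (3.1) and (5.1) it suffices to show that $E_j=O(\lambda^{-\gamma}G)$ for each $j$. We compute the five sizes; Lemma 3.1 then gives the claim. Lemma 3.2 is applied at a fixed time with $\mu=r^{-1}$.

*The term $E_1$.* By (3.3) with $k=\lambda$ and by (5.2),
$$(\partial_t+\mathcal L)(fe^{i\theta})=(\partial_tf+c\,\partial_xf)e^{i\theta}+O(\lambda^{\alpha-1}r^{-5/2}\kappa^{-1/2}G).$$
The operator $\mathcal L$ preserves real functions. Taking imaginary parts and multiplying by $\sqrt2/\lambda$, we find
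$$E_1=O(\lambda^{\alpha-7/6}\kappa^{-1/2}G).$$

*The term $E_2$.* We have $w_p=\sqrt2f\cos\theta+\sqrt2\lambda^{-1}\partial_xf\sin\theta$ and $2\cos^2\theta=1+\cos2\theta$. Hence
$$E_2=O(\lambda^{-1}r^{-2}G)=O(\lambda^{-1/3}G).$$

*The term $E_3$.* By (5.2), $\partial_x^j(f^2)=O(r^{-1-j}G)$ for $j\le4$, and $\partial_t(f^2)=O(\lambda^\alpha r^{-2}G)$. Thus (3.3) with $k=2\lambda$ gives
$$(\partial_t+\mathcal L)(f^2e^{2i\theta})=i\Delta f^2e^{2i\theta}+O(\lambda^\alpha r^{-2}G).$$
The imaginary part of the main term is $\Delta f^2\cos2\theta$. Dividing by $-\Delta$, we get
$$E_3=O(\lambda^{-1}r^{-2}G)=O(\lambda^{-1/3}G).$$

*The term $E_4$.* Since $\partial_t\big(h_{i,r}(y)\big)=-c\sigma(\varphi_i^2-1)$,
$$\partial_tW_f+\widetilde F=(c\sigma)^{-1}\sum_{i=1}^2\partial_t(A_ig_i^2)\,h_{i,r}(y)=O(\lambda^{-\alpha}\kappa G).$$
By (3.2) and (5.3),
$$\mathcal LW_f=O(\lambda^{-\alpha}r^{-1-\alpha}G)=O(\lambda^{-1/3}G),$$
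where we used $(1-2\alpha)/3\le-1/3$.

*The term $E_5$.* By (5.4), the three products $(u+w_t)w_c$, $w_pw_c$ and $w_c^2$ are respectively
$$O(\lambda^{1/3-\alpha}G),\qquad O(\lambda^{1/2-\alpha}\kappa^{1/2}G),\qquad O(\lambda^{2/3-2\alpha}\kappa G).$$
The first coefficient is at most $\lambda^{-1/3}$, and the third is at most the square of the second. ∎

### 6.3 The temporal error

**Lemma 6.3.** $|E_{\rm tem}|\lesssim\Lambda^{-2}\rho$.

*Proof.* In case (A) this error vanishes. In case (B), by (4.1),
$$\Big|\partial_tW_t+\sum_{i=1}^3A_i(g_i^2-1)\Big|=\sigma^{-1}\Big|\sum_{i=1}^3\partial_tA_i\;h_{i,1/\kappa}(\sigma t)\Big|\lesssim\Lambda^{-4}\rho .$$
By (5.5) and (3.2) with $\mu=\Lambda$, we have $|\mathcal LW_t|\lesssim\Lambda^{\alpha-4}\rho\le\Lambda^{-2}\rho$. Finally, $|2uw_t+w_t^2|\lesssim\Lambda^{-3}\rho$. ∎

### 6.4 Conclusion

*Proof of Proposition 2.2.* The pair $(u',R')$ solves (2.1) and equals $(u,R)$ on $\{d\le\tau/2\}$. Lemma 5.2 gives (2.3) and (2.4). It remains to check the lower bound on $R'$, the estimate (2.2) and the upper bounds in Definition 2.1.

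*Lower bound.* By Lemmas 6.1 and 6.2, the second bracket in (4.3) lies between $0$ and $2P$. By (3.8) and Lemma 6.3, on $\{d\ge\tau/2\}$ the first bracket is at least $(\delta/4-C\Lambda^{-2})\rho\ge\delta\rho/8$. Since $R'=R$ elsewhere and $d\le1$, we obtain $R'\ge M^{-8}d^2\rho$ on $I\times\Omega$.

*Smallness.* By (3.5), $\int_\Omega\rho\varphi_2^2\,dx\lesssim1$. Hence $\|P\|_{L^{p/2}(L^1)}\lesssim\Lambda^{-2}$. Together with (4.3), (3.7) and Lemma 6.3, this gives
$$\|R'\|_{L^{p/2}(L^1)}\lesssim M^{-2}+\Lambda^{-2}.$$
For large $M_0$ this implies (2.2).

*Upper bounds.* All parameters in the definition of $W$ are fixed powers of $M$. By (3.4), (3.7) and (4.1), every derivative of $W$ of order at most five is therefore bounded by $M^{C_1}\rho$, where $C_1$ depends only on $\alpha$. By (3.2), the same holds for $\mathcal LW$ and its first derivatives, after increasing $C_1$.

The formulas $u'=u+\partial_xW$ and (4.2) involve $u$ and $R$ without derivatives. They therefore bound $|u'|+|\partial u'|$, $\|u'\|_{C(H^1)}$ and $(R'+|\partial R'|)/\rho$ by a fixed power of $M$. Thus $(u',R')$ is a subsolution of size $M^b$ for an integer $b\ge8$ depending only on $\alpha$. ∎
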